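\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,mathrsfs,hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\C}{C}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\Z}{Z}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\tbG}{\widetilde{\mathbf{G}}}
\newcommand{\tbT}{\widetilde{\mathbf{T}}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\ts}{\tilde{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathscr{E}}
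\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Dih}{\mathrm{Dih}_8}
\newcommand{\ty}[1]{\mathsf{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conjA}{Conjecture A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Alperin's bound and the inductive weight condition]{On Alperin's lower bound and the inductive blockwise Alperin weight condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $\ell$, we embed the irreducible Brauer characters of a Sylow $\ell$-normalizer into those of the whole group, compatibly with automorphisms, Clifford theory and blocks. The embedding is onto only when the Sylow subgroup is normal. To obtain it, we deduce the inductive blockwise Alperin weight condition for all finite simple groups from the numerical weight conjecture, which is the main theorem of a recent preprint of OpenAI.
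\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $\ell$ be a prime, and let $l(G)$ be the number of $\ell$-regular classes of a finite group $G$. Alperin's weight conjecture \cite{Al87} says that $l(G)$ counts the classes of weights of $G$. Keeping only the weights attached to a Sylow subgroup gives the following bound.

\begin{conjA}[Alperin]
One has $l(G)\ge l(\N_G(P))$ for every Sylow $\ell$-subgroup $P$ of $G$.
\end{conjA}

Malle, Navarro and Tiep \cite{MNT23} reduced this to simple groups and settled the prime $2$. They also conjectured that equality forces $P\unlhd G$, which Feng, Mart\'inez and Rossi \cite{FMR26} proved for $\ell=2$. The main theorem of \cite{Fe26} is Conjecture~A for $\ell>5$. That paper also shows that, for $\ell\ne3,5$, the bound comes from an equivariant injection giving central isomorphisms of character triples \cite[Thm.~5.17]{Fe26}. In September 2026, a preprint of OpenAI \cite{OA26} proved the numerical blockwise weight conjecture. This gives Conjecture~A for every prime and every block, but only as an inequality between numbers.

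We prove the structural statement for every prime, with block isomorphisms in place of central isomorphisms, and we determine when equality holds.

\begin{thmB}
Let $\ell$ be any prime, let $G\unlhd A$ be finite groups, and let $P$ be a Sylow $\ell$-subgroup of $G$.
\begin{enumerate}[\rm(i)]
\item There is an $\N_A(P)$-equivariant injection $\Omega\colon\IBr(\N_G(P))\hookrightarrow\IBr(G)$ such that, for all $\theta$,
\[(A_{\Omega(\theta)},G,\Omega(\theta))\succeq_b(\N_A(P)_\theta,\N_G(P),\theta).\]
\item Let $b$ be a block of $G$ with defect group $D$ and Brauer correspondent $b'$. There is an $\N_A(D)_b$-equivariant injection $\IBr(b')\hookrightarrow\IBr(b)$ with the same property, with $D$ in place of $P$.
\item One has $l(G)=l(\N_G(P))$ if and only if $P\unlhd G$.
\end{enumerate}
\end{thmB}

We obtain this by treating all weights at once.

\begin{thmC}
Every finite non-abelian simple group satisfies the inductive blockwise Alperin weight condition at every prime dividing its order. Hence, for all finite groups $G\unlhd A$ and every block $b$ of $G$, there is an $A_b$-equivariant bijection from $\IBr(b)$ to the set of $G$-classes of $b$-weights such that
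\[(A_\varphi,G,\varphi)\succeq_b(\N_A(Q)_\psi,\N_G(Q),\psi)\]
whenever $\varphi$ corresponds to the class of $(Q,\psi)$.
\end{thmC}

The inductive condition is due to Sp\"ath \cite{Sp13} and refines that of Navarro and Tiep \cite{NT11}. The second sentence of Theorem~C is \cite[Conjecture~B]{MRR26}. The condition was known for most families; see \cite{Sp13,Ma14,Sc16,FLZ23,AHL24,Zh26} and the references there. The main open families were types $\ty D$ and $\ty E$, for which there are partial results on unipotent blocks \cite{FLZ19,DLZ21}.

Our proof constructs almost no weights. Applying the numerical theorem to subgroups and central extensions, we show that Brauer characters and weights span isomorphic permutation modules in characteristic $\ell$, and that their cohomology classes agree on average. For general groups this does not determine the two actions. For quasi-isolated blocks outside type $\ty A$, however, the action on Brauer characters is rigid enough that it does, apart from one series in type $\ty E_6$ which we treat by hand. The Jordan reduction of Feng, Li and Zhang \cite{FLZ22} then applies.

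The chain arguments follow Kn\"orr and Robinson \cite{KR89}. The use of Conlon's theorem to compare actions is borrowed from \cite{FW26,Zh26}, and Proposition~\ref{prop:dual} is a variant of the criterion of Brough and Sp\"ath \cite{BS22}.

Theorems~B and~C depend on the classification of finite simple groups and on the preprints \cite{OA26} and \cite{FW26}, whose results are quoted as Theorems~\ref{thm:num} and~\ref{thm:Ainf}. We do not prove the refinements of the weight conjecture that involve Galois automorphisms or character degrees (see \cite{HL26}).

Section~\ref{sec:pre} fixes notation, and Section~\ref{sec:block} discusses block isomorphisms and the reduction theorems. Section~\ref{sec:fix} compares fixed points and gives our criterion. Groups of Lie type are treated in Section~\ref{sec:lie}. Section~\ref{sec:end} deals with the exceptional covering groups and proves Theorems~B and~C.

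%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

Let $k=\overline{\mathbb F}_\ell$. We use the notation of \cite{Na98} and identify blocks with their idempotents. The restriction of a character $\chi$ to $\ell$-regular elements is $\chi^0$. For an $\ell$-group $D$, the map $\Br_D$ deletes from an element of a group algebra all terms not centralized by $D$.

A \emph{weight} of $G$ is a pair $(Q,\psi)$, where $Q$ is an $\ell$-subgroup and $\psi\in\IBr(\N_G(Q))$ is afforded by a projective simple $k[\N_G(Q)/Q]$-module. It \emph{belongs to} a central idempotent $e$ of $kG$ if $\Br_Q(e)$ acts as the identity on that module.

A \emph{datum} $(A,G,e)$ consists of finite groups $G\unlhd A$ and an $A$-invariant central idempotent $e$ of $kG$. The group $\Gamma=A/G$ then acts on two sets:
\begin{itemize}
\item $X=X(G,e)$, the irreducible Brauer characters in the blocks of $e$;
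\item $Y=Y(G,e)$, the $G$-classes of weights belonging to $e$.
\end{itemize}

\begin{thm}[{\cite{OA26}}]\label{thm:num}
For every finite group $G$, every prime $\ell$ and every $\ell$-block $b$ of $G$, one has $|X(G,b)|=|Y(G,b)|$.
\end{thm}

We write $X^H$ for the set of fixed points of $H$. By Burnside's theorem, two finite $\Gamma$-sets are isomorphic if every subgroup has equally many fixed points on them. A group $H$ is \emph{$r$-hypoelementary} if $H/\rO_r(H)$ is cyclic. By Conlon's theorem, such a subgroup has equally many fixed points on two $\Gamma$-sets whose permutation modules in characteristic $r$ are isomorphic. See \cite[Thms.~2.3.2 and~3.5.5]{Bo00}.

\subsection{Brauer characters and weights as simple modules}

Let $\Lambda(A)$ be the skew group algebra of $A$ over the algebra of $k$-valued functions on the set of $\ell$-subgroups of $G$. Write $1_Q$ for the characteristic function of $Q$. This algebra is graded by $\Gamma$; call its identity component $\Lambda(G)$.

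The simple $\Lambda(G)$-modules correspond to the $G$-classes of pairs $(Q,\psi)$ with $\psi\in\IBr(\N_G(Q))$. Here the module $V$ is such that $1_QV$ affords $\psi$. Regarding $\varphi\in\IBr(G)$ as the pair $(1,\varphi)$, we view both $X$ and $Y$ as sets of simple $\Lambda(G)$-modules.

Let $x\in X\sqcup Y$ have module $V$. The action of $G$ extends to a projective representation $\cP_x$ of $A_x$ on $V$ which induces the conjugation action on $\Lambda(G)$ and whose factor set $\alpha$ is inflated from $\Gamma_x$. Let $c_x\in H^2(\Gamma_x,k^\times)$ be the class of $\alpha$. We say that $x$ \emph{extends} if $c_x=1$. For commuting $g,h\in\Gamma_x$ put $c_x(g,h)=\alpha(g,h)/\alpha(h,g)$. In sums, we lift this root of unity to $\mathbb C$.

The map
\[\beta\colon(kA)^G\to\Lambda(A),\qquad a\mapsto\sum_Q1_Q\Br_Q(a),\]
is a graded $A$-equivariant algebra homomorphism, and its image centralizes $\Lambda(G)$. So if $a$ is homogeneous with degree in $\Gamma_x$, then $\beta(a)$ acts on $V$, through $\cP_x$, as a scalar. We call this scalar $\omega_x(a)$.

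%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Block isomorphisms between character triples and the inductive conditions}\label{sec:block}

\subsection{The inductive condition}

We refer to \cite[\S3]{Sp17} and \cite[\S3]{MRR26} for the relation $\succeq_b$, and work with the following form of it.

\begin{defn}
For $x\in X$ and $y\in Y$, write $x\approx y$ if $A_x=A_y$ and $\cP_x,\cP_y$ can be chosen with the same factor set and with $\omega_x=\omega_y$. A \emph{good bijection} for $(A,G,e)$ is an $A$-equivariant bijection $\Omega\colon X\to Y$ with $x\approx\Omega(x)$ for all $x$.
\end{defn}

The relation $\approx$ is preserved by conjugation. Hence it suffices to match orbit representatives, and to treat one block $b$ from each $A$-orbit, with $A_b$ in place of $A$.

If $\varphi\approx(Q,\psi)$, then $(A_\varphi,G,\varphi)\succeq_b(\N_A(Q)_\psi,\N_G(Q),\psi)$. To see this, let $\N_A(Q)_\psi=\N_{A_\varphi}(Q)$ act on $1_QV$. This group contains the centralizer in $A_\varphi$ of any defect group of the block of $\psi$. The elements of $\C_{A_\varphi}(G)$, and the $G$-class sums of elements of $A_\varphi$, are homogeneous and $G$-fixed. As $Q$ acts trivially on $1_QV$, the equality of scalars is the criterion of \cite[Prop.~3.7]{Sp17}.

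An \emph{iBAW bijection} for a block $b$ of $G$ is a bijection as in Theorem~C for $A=G\rtimes\Aut(G)$. By the butterfly theorem \cite[\S3]{Sp17}, any $A$ inducing $\Aut(G)_b$ may be used instead. A simple group is \emph{BAW-good} if it satisfies the inductive blockwise Alperin weight condition. This amounts to an iBAW bijection for every block of its universal $\ell'$-covering group \cite[Thm.~4.4]{Sp17}. The other covering groups then have iBAW bijections as well (see \cite[\S3 and \S4]{MRR26}).

\begin{thm}[Mart\'inez--Rizo--Rossi {\cite[Thm.~C]{MRR26}}]\label{thm:MRR}
If all non-abelian simple groups of order divisible by $\ell$ are BAW-good, then the bijections in Theorem~C exist for all $G\unlhd A$ at the prime $\ell$.
\end{thm}

The next result is \cite[Thm.~5.7]{FLZ22}. Its further hypothesis, Assumption~5.3 of that paper, was removed by Feng and Wu \cite[Thm.~1.3]{FW26}.

\begin{thm}[Feng--Li--Zhang]\label{thm:Jordan}
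Let $\bG$ be simple and simply connected in characteristic $p\ne\ell$, and suppose that $\bG^F$ is the universal covering group of a simple group $S$. Suppose that all quasi-isolated $\ell$-blocks have iBAW bijections in every quasi-simple group $\bK^{F'}$, where $\bK$ is simple and simply connected in characteristic $p$ and its Dynkin diagram is a subdiagram of that of $\bG$. Then $S$ is BAW-good.
\end{thm}

\subsection{The ramification group}

Let $e=b$ be a block. Let $I$ be the set of $t\in\Gamma$ such that $(kAb)^G$ contains a unit $a_t$ of degree $t$. This is Dade's ramification group \cite{Da73}. It is normal in $\Gamma$ and contains the image of $\C_A(G)$. It acts trivially on $X$ and $Y$, because $\beta(a_t)$ identifies each module with its $t$-conjugate.

\begin{lem}\label{lem:obs}
Let $x\in X$ and $y\in Y$ have the same stabilizer $H\le\Gamma$. Then $x\approx y$ in each of the following cases.
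\begin{enumerate}[\rm(i)]
\item The Sylow $r$-subgroups of $H/I$ are cyclic for all $r\ne\ell$.
\item $\cP_x$ and $\cP_y$ are linear representations, and for each $r\ne\ell$ there is a Sylow $r$-subgroup $P$ of $H$ with $\omega_x(a_t)=\omega_y(a_t)$ for all $t\in I\cap P'$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\Z(kGb)$ is local, a homogeneous element of $(kAb)^G$ is a unit or is nilpotent. Thus $\omega_x$ and $\omega_y$ vanish in degrees outside $I$. In degree $t\in I$, every element lies in $\Z(kGb)a_t$. So we must make the factor sets equal and make $\lambda(t)=\omega_x(a_t)/\omega_y(a_t)$ equal to $1$.

Let $\alpha,\alpha'$ be the two factor sets. Sending $a$ of degree $t$ to $\omega_x(a)\bar t$ is an $H$-equivariant homomorphism into the twisted group algebra with factor set $\alpha^{-1}$, and similarly for $y$. Let $E$ be the central extension of $H$ by $k^\times$ with factor set $\alpha'/\alpha$. Then the elements $\lambda(t)\bar t$, for $t\in I$, form a normal subgroup $\tilde I\cong I$ of $E$. A splitting of the extension $E/\tilde I$ of $H/I$ gives the required rescaling of $\cP_y$.

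It suffices to split this extension over a Sylow $r$-subgroup for each $r\ne\ell$. In case (i) this is automatic. In case (ii), $E=k^\times\times H$, and $\lambda|_{I\cap P}$ extends to a linear character of $P$. The graph of that character gives a splitting over $PI/I$.
\end{proof}

\subsection{A Clifford property}\label{ss:dual}

Suppose that $A=G^+\rtimes\cB$, where $G\le G^+$ and $G^+/G$ is an abelian $\ell'$-group. Put
\[\Gamma^\vee=\Hom(G^+/G,k^\times)\rtimes\cB.\]
This group acts on $kG^+$, with a linear character $\delta$ sending $g$ to $\delta(g)g$.

We realize this action in a finite group. Take a finite $Z\le k^\times$ containing all values of the characters $\delta$. Let $\delta$ act on $\widehat G=G^+\times Z$ by $(g,z)\mapsto(g,\delta(g)z)$, and put $\widehat A=\widehat G\rtimes\Gamma^\vee$. We identify $kG^+$ with the part of $k\widehat G$ lying over the inclusion $Z\to k^\times$. Each $\Gamma^\vee$-invariant central idempotent $e$ of $kG^+$ then gives a \emph{dual datum} $(\widehat A,\widehat G,e)$, whose two sets are $X(G^+,e)$ and $Y(G^+,e)$.

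\begin{prop}\label{prop:dual}
Let $(A,G,e)$ be a datum with $A$ as above. Assume that every $G^+$-orbit in $X(G,e)$ contains a character $\varphi$ which satisfies $A_\varphi=G^+_\varphi\cB_\varphi$ and extends both to $G^+_\varphi$ and to $G\cB_\varphi$.
\begin{enumerate}[\rm(i)]
\item Every element of $X(G^+,e)$ extends in the dual datum.
\item If the dual datum has a good bijection, then so does $(A,G,e)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $\tV$ be a simple $kG^+$-module above such a $\varphi$. Its $\varphi$-homogeneous component $V$ is a simple $kG$-module. If $u=(\delta,d)$ stabilizes $\tV$, then $d$ stabilizes the $G^+$-orbit of $\varphi$, so $d\in\cB_\varphi$. An operator on $\tV$ inducing $u$ on $kG^+$ is unique up to a scalar and preserves $V$. Normalize it to act on $V$ as $d$ does in a fixed extension of $V$ to $G\cB_\varphi$. The normalized operators form a linear representation.

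(ii) Let $\tilde x\approx\tilde y$ in the dual datum, with stabilizer $S\le\Gamma^\vee$. By (i), we may take both projective representations to be linear. Let $\tV$ be either of the two modules, and let $\rho$ be the action of $S$ on it. Put $S_0=S\cap\Hom(G^+/G,k^\times)$ and $J=\bigcap_{\delta\in S_0}\ker\delta$. Let $\cB_0$ be the image of $S$ in $\cB$.

Decomposing $\operatorname{End}_{\Lambda(G)}(\tV)$ under conjugation by $G^+/G$ shows that it has basis $\rho(S_0)$. Hence the eigenspaces of $S_0$ are pairwise non-isomorphic simple $\Lambda(G)$-modules, permuted regularly by $G^+/J$. Let $V=\tV^{S_0}$. This defines $x\in X(G,e)$ from $\tilde x$, and $y\in Y(G,e)$ from $\tilde y$.

The module $V$ is stable under $J$ and $\cB_0$. Conversely, if $gd$ stabilizes $V$, then $d$ fixes $\tV$ up to a linear character, so $d\in\cB_0$ and $g\in J$. Thus $A_x=A_y=J\cB_0$. Define
\[\cP(jd)=j\rho(u)|_V\qquad\text{for any }u=(\delta,d)\in S.\]
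The factor set of $\cP$ consists of values of the characters $\delta|_J$. It depends only on $S$, so it is the same for $x$ and $y$.

Now let $a=a_0d\in(kGjd)^G$, and put $a_1=|S_0|^{-1}a_0u\sum_{\delta'\in S_0}\delta'\in(k\widehat A)^G$. Then $\beta(a_1)$ acts as $\omega(a)$ on $V$, and as $0$ on the other eigenspaces. Therefore
\[a_2=\sum_{g\in G^+/G}ga_1g^{-1}\in(k\widehat A)^{\widehat G}\]
acts on $\tV$ as the scalar $|J:G|\,\omega(a)$. The homogeneous components of $a_2$ have degrees in $S$, so this scalar is the same for $\tilde x$ and $\tilde y$. Thus $x\approx y$.

Finally, by Clifford theory, the $A$-orbits on $X(G,e)$ and $Y(G,e)$ correspond to the $\Gamma^\vee$-orbits on $X(G^+,e)$ and $Y(G^+,e)$. So we have matched orbit representatives.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fixed points on Brauer characters and weights}\label{sec:fix}

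In this section $(A,G,e)$ is an arbitrary datum.

\subsection{Commuting pairs}

\begin{prop}\label{prop:pairs}
For commuting $\ell'$-elements $g,h\in\Gamma$,
\[\sum_{x\in X^{\langle g,h\rangle}}c_x(g,h)=\sum_{y\in Y^{\langle g,h\rangle}}c_y(g,h).\]
In particular, $|X^g|=|Y^g|$.
\end{prop}

\begin{proof}
We may assume that $\Gamma=\langle g,h\rangle$, and we use induction on $|\Gamma|$. For $u,v\in\Gamma$, let $\partial(u,v)$ be the difference of the two sides for the pair $(u,v)$.

Let $\alpha\in H^2(\Gamma,k^\times)$. Realize it by a central extension $\Gamma_\alpha$ of $\Gamma$ by an $\ell'$-group $Z$, together with a linear character of $Z$ with idempotent $e_Z$. Put $A_\alpha=A\times_\Gamma\Gamma_\alpha$. The index of $G$ in $A_\alpha$ is prime to $\ell$, so the weights of $A_\alpha$ are exactly the pairs lying above weights of $G$.

By Clifford theory, the elements of $X(A_\alpha,ee_Z)$ above $x\in X$ correspond to the simple modules of a twisted group algebra of $\Gamma_x$ with class $c_x\alpha$, up to inversion. The same holds for $Y$. The number of these modules is
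\[|\Gamma_x|^{-1}\sum_{u,v\in\Gamma_x}(c_x\alpha)(u,v),\]
where every class is evaluated on pairs in the same way as $c_x$. So Theorem~\ref{thm:num} for $A_\alpha$ gives
\[\sum_{u,v\in\Gamma}\alpha(u,v)\,\partial(u,v)=0.\]
By induction, only generating pairs contribute. For these, $\partial(u,v)$ depends only on $u\wedge v\in\bigwedge^2\Gamma$. As $\alpha$ varies, $u\wedge v\mapsto\alpha(u,v)$ runs through all characters of $\bigwedge^2\Gamma$. Fourier inversion gives $\partial(g,h)=0$.
\end{proof}

\subsection{Permutation modules}

We work in the Green ring of $\ell$-permutation modules; see \cite{Br85} and \cite[\S5.5]{Be98}. Write $U(D)$ for the Brauer construction at an $\ell$-subgroup $D$, and $U_G$ for the coinvariants. A virtual module $U$ is zero if and only if every $U(D)$ has zero Brauer character.

\begin{thm}\label{thm:perm}
The $k\Gamma$-modules $kX$ and $kY$ are isomorphic. Hence $|X^H|=|Y^H|$ for every $\ell$-hypoelementary subgroup $H\le\Gamma$.
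\end{thm}

\begin{proof}
\emph{Step 1: a module with coinvariants $kX$.} Let $G^0$ be the set of $\ell$-regular elements of $G$, with $A$ acting by conjugation. Let $\tau$ be the endomorphism of $kG^0$ which multiplies by $e$ and then deletes the $\ell$-singular terms. Let $M(G,e)$ be the summand on which $\tau$ is invertible in Fitting's decomposition. This decomposition is compatible with additive functors. For every $\ell$-subgroup $D\le A$, we claim that
\begin{equation}\label{eq:M}
M(G,e)(D)\cong M(\C_G(D),\Br_D(e)),\qquad M(G,e)_G\cong kX.
\end{equation}

The first isomorphism holds because $\Br_D$ is multiplicative on $D$-fixed elements. For the second, note that the irreducible Brauer characters, reduced modulo $\ell$, form a basis of the dual of $(kG^0)_G$. Each of them, extended by zero, is a linear combination of the ordinary characters in its block. So the transpose of $\tau$ fixes those in $X$ and kills the others.

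\emph{Step 2: an alternating sum.} Consider the chains $\sigma=(Q_1<\dots<Q_n)$, with $n\ge0$, of nontrivial $\ell$-subgroups of $G$. Put $Q_0=1$ and $e_\sigma=\Br_{Q_n}(e)$, and let $G_\sigma$ be the stabilizer of $\sigma$. Let $e_0$ be the sum of the blocks of defect zero in $e$. Define
\[U(G,e)=\sum_{n\ge0}(-1)^n\bigoplus_{|\sigma|=n}M(G_\sigma,e_\sigma)\;-\;kGe_0,\qquad L(G,e)=U(G,e)_G.\]
By \eqref{eq:M}, $L(G,e)$ is the alternating sum of the modules $kX(G_\sigma,e_\sigma)$ over the $G$-classes of chains, minus $kX(G,e_0)$.

Chains in which $Q_1$ is not normal in $Q_n$ cancel in pairs. Indeed, take the least $i$ such that $Q_1$ is not normal in $Q_i$, and insert or delete $\N_{Q_i}(Q_1)$ just before $Q_i$. This changes neither $Q_n$ nor the stabilizer.

The remaining chains with $Q_1=Q$ correspond to the chains of $\N_G(Q)/Q$. Let $\bar e_Q$ be the image of $\Br_Q(e)$ in the group algebra of this quotient. Then $e_\sigma$ maps to $\Br_{Q_n/Q}(\bar e_Q)$. This is because $e$ is supported on $\ell$-regular elements, and such an element centralizes $Q_n$ if it centralizes $Q$ and $Q_n/Q$. Collecting terms, we get
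\begin{equation}\label{eq:rec}
kX-kY=\sum_Q\Ind_{\N_A(Q)G/G}^{\Gamma}L(\N_G(Q)/Q,\bar e_Q),
\end{equation}
where $Q$ runs over the $A$-classes of $\ell$-subgroups of $G$, including $Q=1$.

The left side has zero Brauer character, by Proposition~\ref{prop:pairs}. By induction on $|G|$, it follows that $L(G,e)$ has zero Brauer character for every datum. It remains to prove that $L(G,e)=0$.

\emph{Step 3: Brauer constructions of $U=U(G,e)$.} Let $D\le A$ be an $\ell$-subgroup, and put $C=\C_G(D)$. By \eqref{eq:M}, a $D$-stable chain $\sigma$ contributes $M(C\cap G_\sigma,\Br_{DQ_n}(e))$ to $U(D)$, with sign $(-1)^n$.

Suppose first that $Z=D\cap G\ne1$. Take the largest $i$ with $Z\not\le Q_i$, and insert or delete $Q_iZ$ just after $Q_i$. This preserves $DQ_n$ and the stabilizer in $\N_A(D)$, so all chains cancel. Also $\Br_D(e_0)=0$. Thus $U(D)=0$.

Suppose next that $D\cap G=1$. If $Q_n\not\le C$, take the least $i$ with $Q_i\not\le C$, and insert or delete the nontrivial group $\C_{Q_i}(D)$ just before $Q_i$. After this cancellation, only the chains of $C$ remain.

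Moreover, $\Br_D(e_0)$ is the sum of the blocks of defect zero in $\Br_D(e)$. This is Brauer's first main theorem for $GD$, in which $D$ has normalizer $C\times D$. Indeed, the blocks of $GD$ with defect group $D$ are the $D$-stable blocks $b$ of $G$ of defect zero with $\Br_D(b)\ne0$. Hence
\begin{equation}\label{eq:UD}
U(D)=U(C,\Br_D(e)),
\end{equation}
where the right side refers to the datum $(\N_A(D),C,\Br_D(e))$.

\emph{Step 4: conclusion.} We claim that $U$ involves only indecomposable modules whose vertices meet $G$ trivially. Otherwise, take $D$ maximal among the vertices that occur and meet $G$ nontrivially. Then $U(D)\ne0$ by \cite[Thm.~3.2]{Br85}, contrary to Step~3. So $U$ is a combination of summands of permutation modules $k\Xi$ with $G$ acting freely on $\Xi$.

Let $R\le\Gamma$ be an $\ell$-subgroup, and let $D$ run over the complements of $G$ in the preimage of $R$. For any $\ell$-permutation module $W$ there is a natural map
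\[\Big(\bigoplus_DW(D)\Big)_G\longrightarrow W_G(R).\]
For $W=k\Xi$ it is an isomorphism, because each point in an $R$-stable $G$-orbit is fixed by exactly one complement. So it is also an isomorphism for summands of $k\Xi$.

By \eqref{eq:UD}, $L(G,e)(R)$ is therefore a sum of virtual modules induced from the $L(\C_G(D),\Br_D(e))$. It has zero Brauer character by Step~2. Hence $L(G,e)=0$ for every datum, and \eqref{eq:rec} proves the theorem.
\end{proof}

\begin{cor}\label{cor:transfer}
\begin{enumerate}[\rm(i)]
\item The $\Gamma$-sets $X$ and $Y$ have the same permutation character, and hence the same kernel.
\item Assume that all $x\in X$ extend. If $g,h$ are commuting $\ell'$-elements with $X^g\subseteq X^h$, then $Y^g\subseteq Y^h$.
\item Let $\fS_3$ act through $\Gamma$, and assume that the sign character does not occur in $\QQ X$. Then $\fA_3$ and $\fS_3$ have the same fixed points on $X$, and also on $Y$.
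\end{enumerate}
\end{cor}

\begin{proof}
Part (i) holds because cyclic groups are $\ell$-hypoelementary. In (ii), Proposition~\ref{prop:pairs} gives
\[|Y^g|=|X^g|=\sum_{y\in Y^{\langle g,h\rangle}}c_y(g,h)\le|Y^{\langle g,h\rangle}|.\]
For (iii), note that the sign character occurs exactly when there is an orbit of length $2$ or $6$, and use (i).
\end{proof}

\subsection{A criterion for the inductive condition}

\begin{thm}\label{thm:crit}
Let $e=b$ be a block, and assume that $|X^H|=|Y^H|$ for all $H\le\Gamma$. Then there is a good bijection in each of the following cases.
\begin{enumerate}[\rm(1)]
\item The Sylow $r$-subgroups of $\Gamma/I$ are cyclic for all $r\ne\ell$.
\item All $x\in X$ extend, and the Sylow $r$-subgroups of $\Gamma$ are abelian for all $r\ne\ell$.
\item The prime $\ell$ is odd, all $x\in X$ extend, and the Sylow subgroups of $\Gamma$ of odd order are abelian. A Sylow $2$-subgroup $P$ has an abelian subgroup of index $2$, and $P'=\langle z\rangle$ has order $2$. If $z$ acts trivially on $X$, then $\Gamma$ acts on $X$ through a group of order at most $2$.
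\end{enumerate}
\end{thm}

\begin{proof}
By Burnside's theorem, $X\cong Y$. So case (1) follows from Lemma~\ref{lem:obs}(i).

In the other two cases we first show that every $y\in Y$ extends. Proposition~\ref{prop:pairs} and the equality of fixed point numbers give $c_y(g,h)=1$ for all commuting $\ell'$-elements $g,h\in\Gamma_y$.

Let $E$ be the central extension by $k^\times$ that $c_y$ defines over a Sylow $r$-subgroup of $\Gamma_y$, with $r\ne\ell$. Commuting elements of that subgroup have commuting lifts. So $E=E_0\langle h\rangle$ with $E_0$ abelian and normal, and $E'=\{[u,h]\mid u\in E_0\}$. Such a commutator lies in $k^\times$ only if it is trivial. Hence $E'\cap k^\times=1$, and $E$ splits. (This is Bogomolov's argument \cite{Bo87}.) Thus $c_y=1$.

Lemma~\ref{lem:obs}(ii) now settles case (2), and also case (3) when $z\notin I$.

Assume that we are in case (3) and that $z\in I$. Then the kernel $K$ of the action on $X$ has index at most $2$. Since $\ell$ is odd, we can normalize a unit $a\in(kAb)^G$ of degree $z$ so that $a^2=b$. The preimage $G_1$ of $\langle z\rangle$ has exactly two blocks above $b$, namely $b_\pm=(b\pm a)/2$. In particular, $P$ sends $a$ to $\pm a$.

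Let $x\in X\sqcup Y$ be such that $P\cap\Gamma_x$ is non-abelian. Then the sign $\epsilon(x)=\omega_x(a)$ does not depend on the linear representation $\cP_x$. By Lemma~\ref{lem:obs}(ii), it suffices to match orbit representatives with the same stabilizer and, where it is defined, the same sign.

Let $H\in\{K,\Gamma\}$ be such that $P\cap H$ is non-abelian and $X^H\ne\emptyset$. Choose $g,h\in P\cap H$ with $[g,h]=z$ and $\langle g,h\rangle K=H$. This is possible because $P$ is not the union of two proper subgroups. The elements $g$ and $h$ fix $a$, since $\omega_x$ is $H$-invariant for $x\in X^H$.

Each $x\in X\sqcup Y$ has a unique extension $x_+$ to $G_1$ that belongs to $b_+$. If $x$ is $H$-fixed, then $x_+$ is the restriction of $\cP_x$ twisted by the character $z\mapsto\epsilon(x)$. So $c_{x_+}(g,h)=\epsilon(x)$. Applying Proposition~\ref{prop:pairs} to $G_1$ and $b_+$, we obtain
\[\sum_{x\in X^H}\epsilon(x)=\sum_{y\in Y^H}\epsilon(y).\]

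Thus $X$ and $Y$ have equally many points with a given stabilizer and sign. An element of $P\setminus K$ preserves all signs or reverses all signs, according to its action on $a$. In both cases the orbits can be matched as required.
\end{proof}

\begin{cor}\label{cor:hypo}
If $b$ is a block of a finite group $G$ and $\Out(G)_b$ is $\ell$-hypoelementary, then $b$ has an iBAW bijection.
\end{cor}

\begin{proof}
Take $A=G\rtimes\Aut(G)_b$. Then $kX\cong kY$ as modules for $\Out(G)_b$, and $\Gamma/I$ is a quotient of this group. Apply Conlon's theorem and Theorem~\ref{thm:crit}(1).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Groups of Lie type}\label{sec:lie}

Let $\bG$ be simple and simply connected in characteristic $p\ne\ell$. Let $F$ be a Frobenius endomorphism defining an $\mathbb F_q$-structure, with $q=p^f$, and put $G=\bG^F$. In this section $\bG$ has type $\ty B_n$ or $\ty C_n$ with $p$ odd, or type $\ty D_n$, $\ty E_6$ or $\ty E_7$. We exclude ${}^3\ty D_4$. All other quasi-simple groups $\bG^F$ outside type $\ty A$ have cyclic outer automorphism group \cite[Thm.~2.5.12]{GLS98}.

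Fix a regular embedding $\bG\le\tbG$ as in \cite[\S2]{MS16}, and put $\tG=\tbG^F$. Let $\cB$ be generated by the field automorphism $F_0$ and the graph automorphisms commuting with $F$. Then $\tG\rtimes\cB$ induces $\Aut(G)$. For a semisimple $\ell'$-element $s$ of the dual group, $e_s$ denotes the sum of the blocks in $\cE_\ell(G,s)$ \cite{BM89}. We use the same notation for $\tG$.

\begin{thm}[Geck {\cite{Ge93}}, Feng--Wu {\cite[Thm.~1.3]{FW26}}]\label{thm:Ainf}
Every $\tG$-orbit in $\IBr(G)$ contains a character $\varphi$ which satisfies $(\tG\cB)_\varphi=\tG_\varphi\cB_\varphi$ and extends both to $\tG_\varphi$ and to $G\cB_\varphi$.
\end{thm}

The paper \cite{FW26} leaves aside exceptional Schur multipliers. For those among our groups, $\Out(G)$ is cyclic or $\fS_3$, and the statement is immediate.

For our types, a quasi-isolated element of the adjoint group $\bG^*$ has order $1$, $2$, $3$, $4$ or $6$. In type $\ty D$ its order divides $4$, and in type $\ty E_6$ it divides $6$ \cite{Bo05}.

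\subsection{The stabilizer of a Lusztig series}\label{ss:stab}

Until \S\ref{ss:centre} we assume that $\ell\nmid|\Z(\bG)|$. Then $\ell$ is good, except when $\ell=2$ in type $\ty E_6$ or $\ell=3$ in type $\ty E_7$. We have $\tG=G^+\times\rO_\ell(\Z(\tG))$, where $G^+/G$ is an $\ell'$-group. We identify the blocks, Brauer characters and weights of $\tG$ with those of $G^+$, and use the dual action of \S\ref{ss:dual}.

Fix an $\ell'$-element $s\in\bG^{*F}$ of order $1$, $2$, $3$, $4$ or $6$, and an $\ell'$-element $\ts\in\tbG^{*F}$ above it. Let $\Gamma$ be the stabilizer of $e_{\ts}$ in $\Gamma^\vee$. Put $X=X(\tG,e_{\ts})$ and $Y=Y(\tG,e_{\ts})$. By Theorem~\ref{thm:Ainf} and Proposition~\ref{prop:dual}(i), all $x\in X$ extend.

Let $\bC=\C^\circ_{\bG^*}(s)$, and let $\cU$ be the set of unipotent characters of $\bC^F$. Choose an $F$-stable Borel pair of $\bC$, with torus $\bS$ and simple roots $\Delta_s$. Let $\Phi$ be the root system of $\bG^*$ with respect to $\bS$. Let $\cA$ be the group of automorphisms of $\Phi$ that fix $s$ and stabilize $\Delta_s$.

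Represent $s$ by a point of the fundamental alcove, as in \cite[\S3]{Bo05}. Then $\Delta_s$ becomes a proper subset of the extended Dynkin diagram $\widetilde\Delta$, and $\cA$ becomes the full stabilizer of that point in $\Aut(\widetilde\Delta)$. The group $\Aut(\widetilde\Delta)$ is as follows.
\[\begin{array}{c|c|c|c}
\ty B_n,\ \ty C_n,\ \ty E_7&\ty E_6&\ty D_n\ (n>4)&\ty D_4\\ \hline
C_2&\fS_3&\Dih&\fS_4
\end{array}\]

\begin{lem}\label{lem:stab}
There is an element $a_F\in\cA$ such that the following hold, with $\cA^F=\C_{\cA}(a_F)$.
\begin{enumerate}[\rm(i)]
\item $\Gamma$ is a quotient of $\cA^F\times\langle u\rangle$, where $\langle u\rangle\cong\ZZ$, and $a_Fu^f$ maps to $1$.
\item Jordan decomposition identifies $\cE(\tG,\ts)$ with $\cU$. Here $\cA^F$ acts through its action on $\Delta_s$, and $u$ acts trivially.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the group generated by $F_0$, the graph automorphisms commuting with $F$, and conjugation by $\tbG^{*F}$, all acting on $\tbG^*$. An element $v$ of this group that fixes $s$ sends $\ts$ to $\ts z$, with $z$ a central $\ell'$-element. By duality, $v$ and $z$ define an element of $\Gamma$, and every element of $\Gamma$ arises in this way.

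Modulo $\bC^F$, the element $v$ stabilizes the Borel pair. It then acts on $\bS$ as $x\mapsto\theta(x)^{p^i}$, where $\theta\in\Aut(\Phi)$ and $i\in\ZZ$. Let $(\theta_F,f)$ be the pair given by $F$. By the isogeny theorem and Lang's theorem, the classes of the elements $v$ modulo $\bC^F$ correspond exactly to the pairs $(\theta,i)$ with
\[\theta(\Delta_s)=\Delta_s,\qquad\theta\theta_F=\theta_F\theta,\qquad\theta(s)^{p^i}=s.\]

Let $w_s$ be the longest element of the Weyl group $W(\bC)$, and put $\iota=-w_s$. Then $\iota$ inverts $s$ and commutes with every $\theta$ stabilizing $\Delta_s$. By our assumption on the order of $s$, we have $s^p=s^{\pm1}$. Put $u=(1,1)$ if $s^p=s$, and $u=(\iota,1)$ otherwise. Write $(\theta_F,f)=a_Fu^f$. The pairs above then form the group $\cA^F\times\langle u\rangle$, which proves (i).

Jordan decomposition for $\tG$ is compatible with linear characters \cite[Thm.~7.1]{DM90} and with automorphisms \cite[Thm.~3.1]{CS13}. Field and diagonal automorphisms fix all unipotent characters. A graph automorphism of a simple factor can move unipotent characters only in type $\ty D_{2m}$ \cite[Thm.~4.5.11]{GM20}. Now $\iota$ preserves each component of $\Delta_s$, and is trivial on those of type $\ty D_{2m}$. This proves (ii).
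\end{proof}

The Deligne--Lusztig characters belonging to $e_{\ts}$ can be written $R_w(\ts t)$. Here $w\in W(\bC)$, and $t$ is a $wF$-fixed $\ell$-element of the preimage of $\bS$ in $\tbG^*$. They satisfy $R_w(\ts t)^0=R_w(\ts)^0$.

\begin{lem}\label{lem:u}
The element $u$ acts trivially on $X$ and $Y$, unless $\bG$ has type $\ty E_7$ and $s=1$.
\end{lem}

\begin{proof}
By Corollary~\ref{cor:transfer}(i), it suffices to consider $X$. If $\ell$ is good, then $\cE(\tG,\ts)$ is a basic set \cite{GH91}, and Lemma~\ref{lem:stab} applies. So let $\bG$ have type $\ty E_6$ or $\ty E_7$. We show that $u$ fixes $\chi^0$ for each $\chi\in\cE(\tG,\ts t)$. Multiplying $\chi$ by a linear character of $\ell$-power order, we may assume that $t\in[\tbG^*,\tbG^*]$.

Up to $W(\bC)$, the element $u$ acts on $\bS$ as the $r$-th power map, where $r=\pm p$. So $u$, or $u^{-1}$ depending on conventions, sends each $R_w(\ts t)$ to $R_w(\ts t^r)$. Let $\sigma$ be the Galois automorphism that fixes the $\ell'$-roots of unity and raises the $\ell$-power roots of unity to the $r$-th power. It has the same effect on each $R_w(\ts t)$.

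Suppose that $\C_{\tbG^*}(\ts t)$ has no component of type $\ty E$. Then its components have type $\ty A$, with at most one of type $\ty D$. In this case a character in the series is determined by its scalar products with the Deligne--Lusztig characters \cite[\S6]{DM90}. So the image of $\chi$ is $\chi^\sigma$, and $(\chi^\sigma)^0=\chi^0$.

Otherwise $\C_{\tbG^*}(\ts t)=\C_{\tbG^*}(\ts)$ is a Levi subgroup of type $\ty E_6$, and $t$ is central in it. Then $\chi^0=\chi_1^0$ for some $\chi_1\in\cE(\tG,\ts)$, and $u$ fixes $\chi_1$.
\end{proof}

\begin{lem}\label{lem:two}
Let $\ell=2$, let $\bG$ have type $\ty E_6$, and let $\cA^F=\fS_3$. Then one of the following holds.
\begin{enumerate}[\rm(i)]
\item $\Delta_s$ has type $\ty A_2^3$, and $\cE(\tG,\ts)$ is a basic set.
\item $\Delta_s$ has type $\ty D_4$, and the $\chi^0$ with $\chi\in\cE(\tG,\ts)$ span $\QQ X$.
\end{enumerate}
The spanning statement also holds for the unipotent series of $\tG$ when $G$ has untwisted type $\ty D_4$ and $\ell=2$.
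\end{lem}

\begin{proof}
The element $s$ has order $3$, and $a_F=1$. The two $\fS_3$-fixed points of order $3$ in the alcove give the stated types.

Let $T_w$ be the finite torus attached to $w$. The extension of $R_w(\ts)^0$ by zero is $|T_w|_\ell^{-1}\sum_tR_w(\ts t)$. So the functions $R_w(\ts)^0$ are orthogonal and nonzero, as $w$ runs over the $F$-classes of $W(\bC)$.

In type $\ty A_2^3$, each $\C_{\tbG^*}(\ts t)$ is a Levi subgroup of $\C_{\tbG^*}(\ts)$, and all characters concerned are uniform. Let $\chi\in\cE(\tG,\ts t)$ have unipotent label $\lambda$. Apply Lusztig induction from this Levi subgroup to $\lambda$, and let $\xi\in\ZZ\cE(\tG,\ts)$ be the Jordan correspondent of the result. Expanding in Deligne--Lusztig characters gives $\chi^0=\pm\xi^0$. Together with the previous paragraph, this proves (i).

For a group of untwisted type $\ty D_4$ with connected centre and $q$ odd, the number of unipotent $2$-Brauer characters equals the number of unipotent classes \cite[\S2]{Ge94}. This number is $13$. In (ii), $\bC$ is a Levi subgroup of this type, so $|X|=13$ by \cite{BR03}. Since $W(\ty D_4)$ has $13$ conjugacy classes, the $R_w(\ts)^0$ form a basis in both remaining cases.
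\end{proof}

\subsection{One series in type $\ty E_6$}

For a block $b$ of $e_{\ts}$, write $X_b=X(\tG,b)$ and $Y_b=Y(\tG,b)$.

\begin{lem}\label{lem:A2}
Let $\bG$ have type $\ty E_6$, let $\cA^F=\fS_3$, and let $\Delta_s$ have type $\ty A_2^3$. For each $\fS_3$-stable block $b$, the groups $\fA_3$ and $\fS_3$ have the same fixed points on $X_b$, and also on $Y_b$.
\end{lem}

\begin{proof}
Here $a_F=1$. So $G=\ty E_6^\varepsilon(q)$ with $\varepsilon=\pm1$ and $q\equiv\varepsilon\pmod3$, and $\bC^F$ has type $\ty A_2(\varepsilon q)^3$. The set $\cU$ consists of the triples of partitions of $3$, and $\fS_3$ permutes the entries.

The series $\cE(\tG,\ts)$ is a basic set, and $\fS_3$ is $3$-hypoelementary. So $X\cong\cU$ by Conlon's theorem. This proves the assertion for $X$. It also shows that $|Y|=27$ and $|Y^{\fA_3}|=3$.

We use the following notation. Let $(\tbT,\theta)$ be dual to a pair consisting of $\ts$ and an $F$-stable maximal torus containing it. Put $\tT=\tbT^F$, $Q=\rO_\ell(\tT)$ and $N=\N_{\tG}(\tbT)$. Suppose that $\C_{\tbG}(Q)=\tbT$. Then $\N_{\tG}(Q)=N$, and the blocks of $N$ above $\theta$ induce to blocks of $e_{\ts}$ \cite[Thm.~3.2]{BM89}.

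\emph{The case $\ell\ge5$.} Let $m$ be the order of $\varepsilon q$ modulo $\ell$. The block of a character in $\cE(\tG,\ts)$ determines the triple of $m$-cores of its label \cite[Thm.~4.1]{CE99}.

Suppose that $m\notin\{1,3\}$. A triple with three distinct entries then has a non-constant triple of $m$-cores, so it does not lie in $b$. Hence the sign character does not occur in $\QQ X_b$, and Corollary~\ref{cor:transfer}(iii) applies.

Suppose that $m\in\{1,3\}$. Take $\tbT$ to be the centralizer of a Sylow $d$-torus, where $d$ is the order of $q$ modulo $\ell$. This is a maximal torus, and $\C_{\tbG}(Q)=\tbT$ by \cite[Prop.~2.2]{CE94}. The group $N_\theta/\tT$ is $\fS_3^3$ or $C_3^3$, so it is an $\ell'$-group with $27$ classes.

We use two results of Sp\"ath and of Cabanes and Sp\"ath \cite{CS19}, in the form recorded in \cite[Prop.~5.4 and Thm.~5.5]{Fe26}. First, $\theta$ extends to $N_\theta$. Second, there is an injection $\Irr(N)\to\Irr(\tG)$, compatible with automorphisms and linear characters, which maps $\Irr(N\mid\theta)$ into $\cE(\tG,\ts)$. By the first result, $\Irr(N\mid\theta)$ gives $27$ weights $(Q,\psi)$, and these make up all of $Y$. By the second, $Y\cong\cU$.

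\emph{The case $\ell=2$.} Since $|Y^{\fA_3}|=3$, it suffices to find two $\fS_3$-fixed elements of $Y$.

The group $\bC$ has a maximal torus on which $F$ acts as the $\varepsilon q$-th power map. Twist it by $(w,w,w)\in\fS_3^3=W(\bC)$, and let $(\tbT,\theta)$ be the dual pair. The $\tG$-class of this pair is $\Gamma$-stable, and $N_\theta/\tT\cong\C_{\fS_3}(w)^3$. We use $w=1$ and, when $4\mid q+\varepsilon$, also a reflection $w$.

In both cases $\C_{\tbG}(Q)=\tbT$. If $w=1$, then $Q$ contains all involutions of $\tbT\cap\bG$. No root is trivial on all of these, and $W(\ty E_6)$ acts faithfully on them.

If $w$ is a reflection, then $Q$ contains $\beta_i^\vee(\sqrt{-1})$ for three orthogonal roots $\beta_1,\beta_2,\beta_3$. A root trivial on these elements is orthogonal to each $\beta_i$, so it is one of a single pair $\pm\alpha$. A Weyl group element fixing them fixes each $\beta_i$, so it is $1$ or $s_\alpha$. By Lang's theorem, $\alpha$ maps $\tT$ onto the $(q-\varepsilon)$-th roots of unity. Hence some $t\in Q$ has $\alpha(t)=-1$, and $s_\alpha$ moves this $t$.

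For the first weight, take $w=1$. We have $H^2(\fS_3^3,k^\times)=1$, and $k\fS_3^3$ has exactly one projective simple module. So there is exactly one weight $(Q,\psi)$ with $\psi$ above $\theta$. Its class is $\Gamma$-fixed.

For the second weight, take $w=1$ if $4\mid q-\varepsilon$, and a reflection otherwise. Let $D$ be a Sylow $2$-subgroup of $N_\theta$, so that $D/Q\cong C_2^3$. The lattice of $\ty A_2^3$ has odd index in that of $\ty E_6$. Therefore $Q=\rO_2(\Z(\tG))\times M_1\times M_2\times M_3$, where the $i$-th generator of $D/Q$ acts only on $M_i$. Its centralizer in $M_i$ has index $(q-\varepsilon)_2$ or $(q+\varepsilon)_2$ respectively, which is at least $4$.

A subgroup of $D/Q$ that acts nontrivially on exactly $j$ factors has order at most $2^j$, and its centralizer in $Q$ has index at least $4^j$. So $Q$ is the unique abelian subgroup of its order in $D$. Hence $\N_{\tG}(D)\le N$.

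Put $K=\rO_{2'}(\tT)$. Since $D/Q$ is self-normalizing in $N_\theta/\tT$, we have $\N_{N_\theta}(D)=D\times\C_K(D)$. Restriction to $\C_K(D)$ is injective on the $D$-fixed characters of $K$. So $\N_{N_\theta}(D)$ is the stabilizer of $\theta|_{\C_K(D)}$ in $\N_N(D)$, and inducing this character gives a weight $(D,\psi')$ in $Y$. Its class depends only on that of $(\tbT,\theta)$, so it is $\Gamma$-fixed. It differs from the first weight because $D$ is non-abelian.
\end{proof}

\subsection{Primes not dividing the order of the centre}

\begin{prop}\label{prop:main}
Let $\ell\nmid|\Z(\bG)|$, and let $s\in\bG^{*F}$ be an $\ell'$-element of order $1$, $2$, $3$, $4$ or $6$. Then every block in $\cE_\ell(G,s)$ has an iBAW bijection.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:dual}, it suffices to find a good bijection in the dual datum for each block $b$ of $e_{\ts}$. If $\bG$ has type $\ty E_7$ and $s=1$, then $\Gamma$ is cyclic, and Theorems~\ref{thm:perm} and~\ref{thm:crit}(1) apply. Otherwise $\Gamma$ acts on $X$ and $Y$ through $\cA^F$, and $a_F$ acts trivially, by Lemmas~\ref{lem:stab} and~\ref{lem:u}.

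We first show that $|X_b^H|=|Y_b^H|$ whenever $H\le\cA^F$ stabilizes $b$. It is enough to find a cyclic group $C\le\cA^F$ that has the same fixed points as $H$ on $X_b$ and on $Y_b$. Indeed, if $C$ stabilizes $b$, then Theorem~\ref{thm:perm} applies. If it does not, then both fixed sets are empty. We may therefore assume that $H$ is not cyclic. This disposes of types $\ty B$, $\ty C$ and $\ty E_7$.

\emph{Suppose that $H\cong\fS_3$.} Then $\bG$ has type $\ty E_6$ or $\ty D_4$, and $a_F=1$. We take $C=\fA_3$. If $\Delta_s$ has type $\ty A_2^3$, this is Lemma~\ref{lem:A2}.

Otherwise, the diagrams show that $H$ acts trivially on $\Delta_s$, or permutes three components of type $\ty A_1$, or acts on a component of type $\ty D_4$. In each case its orbits on $\cU$ have length $1$ or $3$. By \cite{GH91} and Lemma~\ref{lem:two}, $\QQ X$ is a quotient of $\QQ\cU$. So it does not contain the sign character, and Corollary~\ref{cor:transfer}(iii) applies.

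\emph{In the remaining cases $\bG$ has type $\ty D_n$}, so $\ell$ is odd and good. The four end nodes of $\widetilde\Delta$ form two pairs; for $n=4$ there are three ways to pair them. Let $\gamma_1$ and $\gamma_2$ be the transpositions of the two pairs. Put $z=\gamma_1\gamma_2$ and $V_1=\langle\gamma_1,\gamma_2\rangle$. The stabilizer $\Dih$ of the pairing has centre $\langle z\rangle$. Its other subgroups of order $4$ are a cyclic group $C_4$ and a four-group $V_2$, which is transitive on the end nodes. For a suitable pairing, either $H=V_1$ or $H\ge V_2$.

We claim that
\begin{equation}\label{eq:z}
V_1\le\cA^F\quad\Longrightarrow\quad X^z=X^{V_1}\ \text{ and }\ Y^z=Y^{V_1}.
\end{equation}
Indeed, $\Delta_s$ is then a proper $V_1$-stable subset of $\widetilde\Delta$, so none of its components meets both pairs. Also $a_F\in V_1$, so $F$ does not interchange the two sides. Hence $\cU$ is a direct product in which $\gamma_1$ and $\gamma_2$ act on different factors, and $\cU^z=\cU^{V_1}$. Since $\cE(\tG,\ts)$ is a basic set, Conlon's theorem at the prime $2$ gives $X^z=X^{V_1}$. Corollary~\ref{cor:transfer}(ii), applied to $z$ and $\gamma_1$, gives the statement for $Y$. This proves \eqref{eq:z}, and settles the case $H=V_1$.

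Now let $H\ge V_2$. The point of the alcove representing $s$ has equal coordinates at the four end nodes, so $\cA=\Aut(\widetilde\Delta)$. Also $a_F\in\C_{\cA}(V_2)=V_2$. If $\cA^F=V_2$, then $a_F\ne1$, and the action factors through the cyclic group $V_2/\langle a_F\rangle$.

Otherwise we may assume that $\Dih\le\cA^F$. Each of $V_2$, $C_4$ and $\Dih$ contains $z$, and generates $\Dih$ together with $V_1$. By \eqref{eq:z}, these three groups have the same fixed points on $X$ and on $Y$. If $\cA^F=\fS_4$, this applies to all three Sylow $2$-subgroups, so $V_2$ and $\fS_4$ also have the same fixed points. In every case we can take $C=C_4$.

It remains to check condition (2) or (3) of Theorem~\ref{thm:crit}. All $x\in X_b$ extend. The group $\Gamma_b$ is a quotient of $\cA_b\times\ZZ$, where $\cA_b$ is the stabilizer of $b$ in $\cA^F$. So condition (2) holds, unless $\cA_b$ is $\Dih$ or $\fS_4$ and $z$ has nontrivial image in $\Gamma$.

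In that case $\ell$ is odd, and the Sylow subgroups of $\Gamma_b$ are as required in (3). Suppose that $z$ acts trivially on $X_b$. Then so does $V_1$, by \eqref{eq:z}, and hence so does its normal closure in $\cA_b$. This normal closure has index at most $2$. Thus condition (3) holds.
\end{proof}

\subsection{Primes dividing the order of the centre}\label{ss:centre}

\begin{prop}\label{prop:centre}
If $\ell$ divides $|\Z(\bG)|$, then every quasi-isolated block of $G$ has an iBAW bijection.
\end{prop}

\begin{proof}
Let $T=\tG/G\Z(\tG)$, which is an $\ell$-group. The group $\Out(G)=T\rtimes\cB$ is $\ell$-hypoelementary, except possibly for untwisted $\ty E_6$ with $\ell=3$ and untwisted $\ty D_4$ with $\ell=2$. By Corollary~\ref{cor:hypo}, only these two cases remain.

Let $G_\ell/G$ be the Sylow $\ell$-subgroup of $\tG/G$, and put $A=G_\ell\rtimes\cB$. The Sylow $r$-subgroups of $A/G$ are abelian for $r\ne\ell$. All Brauer characters of $G$ extend to their stabilizers in $A$, by Theorem~\ref{thm:Ainf} and \cite[Thms.~8.11 and~8.29]{Na98}. So, by Theorem~\ref{thm:crit}(2), we only need to compare fixed points.

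Here $s^2=1$, and we choose the lift $\ts$ in $[\tbG^*,\tbG^*]$ with $\ts^2=1$. Now put $X=X(G,e_s)$ and $Y=Y(G,e_s)$. The set of orbits $X/T$ is identified with $X(\tG,e_{\ts})$.

\emph{Type $\ty E_6$, $\ell=3$.} On a maximally split torus of $\tbG^*$, the map $F_0$ acts as the $p$-th power. The graph automorphism acts as inversion composed with the longest element of the Weyl group. So each of them sends $R_w(\ts t)$ to $R_w(\ts t^r)$, with $r=p$ or $r=-1$. Both fix all unipotent characters of $\tG$. The argument in the proof of Lemma~\ref{lem:u} now shows that $\cB$ acts trivially on $X/T$.

Let $K$ be the centralizer of $T$ in the Hall $3'$-subgroup of the abelian group $\cB$. Then $K$ stabilizes each $T$-orbit in $X$, commutes with $T$, and has order prime to $3$. So it acts trivially on $X$, and therefore on $Y$. As $\Out(G)/K$ is $3$-hypoelementary, Theorem~\ref{thm:perm} gives the result for every block.

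\emph{Type $\ty D_4$, $\ell=2$.} Here $s=1$, and $\Out(G)=(T\rtimes\fS_3)\times\langle F_0\rangle$ with $T\rtimes\fS_3\cong\fS_4$. By Lemma~\ref{lem:two}, the map $F_0$ acts trivially on $\QQ[X/T]$, and the sign character of $\fS_3$ does not occur in this module. The same holds for $\QQ[Y/T]$, by Corollary~\ref{cor:transfer}(i). As above, the odd part of $\langle F_0\rangle$ acts trivially on $X$ and $Y$, so we factor it out.

A subgroup $H$ of the quotient is $2$-hypoelementary unless it maps onto $\fS_3$. In that case let $H_1\le H$ be the preimage of $\fA_3$, which is $2$-hypoelementary. By the Frattini argument, $H=H_1\langle h\rangle$, where $h$ normalizes a subgroup $\langle\rho\rangle\le H_1$ of order $3$.

Since $\C_T(\rho)=1$, coprime action shows that $X^\rho\to(X/T)^\rho$ and $Y^\rho\to(Y/T)^\rho$ are bijections. The element $h$ acts trivially on $(X/T)^\rho$ and $(Y/T)^\rho$, because the sign character does not occur. Thus $H$ and $H_1$ have the same fixed points on $X$ and on $Y$, and Theorem~\ref{thm:perm} applies.
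\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Exceptional covering groups and the main theorems}\label{sec:end}

\begin{prop}\label{prop:exc}
Let $S$ be a simple group of Lie type, not of type $\ty A$, with an exceptional Schur multiplier. Then $S$ is BAW-good for every non-defining prime $\ell$ dividing $|S|$.
\end{prop}

\begin{proof}
By \cite[Table~6.1.3]{GLS98} and Corollary~\ref{cor:hypo}, we may assume that $S$ is $\Omega_8^+(2)$ or ${}^2\ty E_6(2)$. Then $\Out(S)=\fS_3$. By the same corollary, we need only consider $\ell\ge5$ and blocks $b$ that are stable under $\fS_3$. Blocks with cyclic defect groups satisfy the inductive condition by \cite[Thm.~1.1]{KS16}. So we may assume that $b$ has maximal defect and that $|S|_\ell=\ell^2$, with $\ell\in\{5,7\}$.

The group $\fS_3$ fixes no nontrivial character of the Schur multiplier \cite{Atlas}. So $b$ is a block of $S$, and we may regard it as a block in some $\cE_\ell(\bG^F,s)$. It contains a character of $\ell'$-degree, so $s$ centralizes a Sylow $\ell$-subgroup of $\bG^{*F}$.

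The centralizer of that subgroup is a maximal torus. For $\Omega_8^+(2)$ it has order $5^2$. For ${}^2\ty E_6(2)$ it is $C_3^2\times C_5^2$ or $C_3\times C_7^2$. Hence $s^3=1$. Proposition~\ref{prop:main} now shows that $X\cong Y$ as $\fS_3$-sets, and Theorem~\ref{thm:crit}(1) applies to the covering group.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Corollary~\ref{cor:hypo} covers the simple groups with cyclic outer automorphism group. These include the sporadic groups, the Tits group, and $\fA_n$ for $n\ne6$. The inductive condition holds for $\fA_6$ by \cite{Ma14}, in defining characteristic by \cite[Thm.~C]{Sp13}, and for all $\mathrm{PSL}_n(q)$ and $\mathrm{PSU}_n(q)$ by \cite{FLZ23}.

By Proposition~\ref{prop:exc}, we are left with groups whose universal covering group is $\bG^F$, in characteristic different from $\ell$. We check the hypothesis of Theorem~\ref{thm:Jordan} for a quasi-simple group $\bK^{F'}$. It holds by \cite{FLZ23} if $\bK$ has type $\ty A$, and by Corollary~\ref{cor:hypo} if $\Out(\bK^{F'})$ is cyclic. In all other cases it holds by Propositions~\ref{prop:main} and~\ref{prop:centre}.

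So every simple group is BAW-good. Theorem~\ref{thm:MRR} gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~B]
The weights of $G$ with first component $P$ are the pairs $(P,\theta)$ with $\theta\in\IBr(\N_G(P))$. The $b$-weights with first component $D$ are the pairs $(D,\theta)$ with $\theta\in\IBr(b')$. Restricting the inverses of the bijections in Theorem~C gives (i) and (ii).

We turn to (iii). The case $\ell=2$ is proved in \cite{FMR26}, so let $\ell$ be odd.

We first check that a non-abelian simple group $S$ with $\ell\mid|S|$ has a block of non-maximal defect. It has a block of defect zero, unless $\ell=3$ and $S$ is $Suz$, $Co_3$ or an alternating group \cite[Cor.~2]{GO96}. The two sporadic groups have $3$-blocks of defect one \cite{Atlas}, and $\fA_6$ has a $3$-block of defect zero. For the other $\fA_n$, take a block covered by the block of $\fS_n$ with $3$-core $(3,1)$, $(3,1,1)$ or $(5,3,1)$, according to the residue of $n$ modulo $3$.

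Let $G$ be a counterexample to (iii) of least order. Then $P$ is not normal and, by Theorem~\ref{thm:num}, the first component of every weight of $G$ is a Sylow subgroup. Let $N$ be a minimal normal subgroup of $G$.

Any weight $(\bar Q,\psi)$ of $G/N$ gives a weight $(Q,\psi)$ of $G$, where $Q$ is a Sylow subgroup of the preimage of $\bar Q$. Indeed, $\N_G(Q)/Q$ maps onto $\N_{G/N}(\bar Q)/\bar Q$ with kernel an $\ell'$-group. By minimality, $PN\unlhd G$. Every weight of $PN$ lies below a weight of $G$ with the same first component, so minimality gives $G=PN$.

Put $P_0=P\cap N$ and $H=\N_N(P_0)$. By Green's theorem, $l(G)$ is the number of $P$-orbits on $\IBr(N)$. Since $\N_G(P)/P\cong\C_{H/P_0}(P)$, the Glauberman correspondence gives $l(\N_G(P))=|\IBr(H)^P|$. By (i), there is a $P$-equivariant injection $\IBr(H)\to\IBr(N)$ whose image lies in blocks of maximal defect. Equality therefore forces two things: $P$ fixes every element of $\IBr(N)$, and every block of $N$ has maximal defect.

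The second condition shows that $N$ is not a product of non-abelian simple groups of order divisible by $\ell$. Also $N$ is not an $\ell$-group, since $G\ne P$. So $N$ is an $\ell'$-group. Then $P$ fixes every irreducible character of $N$, and hence every conjugacy class. By coprime action, $\C_N(P)$ meets every class of $N$, so $\C_N(P)=N$. Thus $P\unlhd G$, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
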